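\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\kA}{\mathcal{A}}
\newcommand{\kC}{\mathcal{C}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kI}{\mathcal{I}}
\newcommand{\kJ}{\mathcal{J}}
\newcommand{\kU}{\mathcal{U}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cp}{\operatorname{cap}}
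\newcommand{\var}{\operatorname{Var}}
\newcommand{\per}{\operatorname{Per}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\vspace{0.2cm}\noindent\underline{Step #1.}}

\begin{document}

\title{\bf Boundary of the Range at High Temperature:\\ the Hydrophobic Polymer is a Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n$ steps of a simple random walk on $\Z^d$, $d\ge3$, penalized at inverse temperature $\beta$ by the size of the boundary of its range. In the whole regime $n^{-2/d}\ll\beta\ll1$, we compute the free energy and show that the range is asymptotically a Euclidean ball, with radius of order $(n/\sqrt\beta)^{1/(d+1)}$. The surface tension and the local law of the boundary are explicit in terms of random interlacements. This confirms, in the transient case, the prediction of Berestycki and Yadin that the shape becomes rotationally invariant at high temperature.
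\end{abstract}

\section{Introduction}
Fix $d\ge3$, and denote by $\R_n=\{S_0,\dots,S_n\}$ the range of a simple random walk on $\Z^d$ started at the origin. The boundary $\partial\Lambda$ of a set $\Lambda\subset\Z^d$ consists of the sites of $\Lambda$ having a neighbor outside $\Lambda$. This paper is about the polymer measure
\begin{equation}\label{def-Q}
d\Q_n^\beta=\frac{1}{Z_n(\beta)}\,e^{-\beta|\partial\R_n|}\,d\pp,\qquad
Z_n(\beta)=\E\big[e^{-\beta|\partial\R_n|}\big].
\end{equation}
Berestycki and Yadin \cite{BY} introduced it, in continuous time, as a random walk construction of a Wulff crystal. It describes a hydrophobic chain, which folds so as to avoid contacts with the solvent. For fixed $\beta$, they proved that the diameter is of order $n^{1/3}$ in the plane. For $d\ge3$ they obtained one-sided bounds on the diameter and on the volume, at the length scale $n^{1/(d+1)}$. They conjectured a limit shape, and predicted that it forgets the lattice and becomes rotationally invariant as $\beta\to0$. The opposite limit was treated by Biskup and Procaccia \cite{BP}, who proved a shape theorem for a related planar model when $n\to\infty$ and then $\beta\to\infty$.

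The same model led Asselah and Schapira to study $|\partial\R_n|$ in the transient case. After the law of large numbers of Okada \cite{Ok}, they obtained variance bounds and, for $d\geq4$, a central limit theorem \cite{AS1}. They then estimated the downward deviations \cite{AS2}, and deduced that the polymer starts to fold when $\beta$ is of order $n^{-2/d}$. When the volume of the range is penalized instead of its boundary, the free energy is known \cite{DV}, and the range is a ball \cite{Bo,BC,DFSX}. For \eqref{def-Q} and $d\ge3$, the works above give neither the free energy nor the shape of the folded polymer.

We determine both at all high temperatures beyond the folding scale, that is when
\begin{equation}\label{regime}
\beta\to0\qquad\text{and}\qquad \beta\, n^{2/d}\to\infty .
\end{equation}
Unless otherwise stated, limits are taken in the sense of \eqref{regime}, with no other relation between $\beta$ and $n$. A statement holds \emph{eventually} if, for some $\beta_0>0$, it holds whenever $\beta\le\beta_0$ and $\beta n^{2/d}\ge1/\beta_0$.

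The answer involves Sznitman's random interlacements \cite{Sz1}. For $u\ge0$, this is the random set $\kI^u\subset\Z^d$ such that $\pp(A\cap\kI^u=\emptyset)=e^{-u\cp(A)}$ for all finite $A$, where $\cp$ is the capacity (see \eqref{cap}). We set
\begin{equation}\label{def-sigma}
W(u)=\pp(0\in\partial\kI^u),\qquad\text{and}\qquad
\sigma=\sqrt{\frac2d}\int_0^\infty\sqrt{W(s^2)}\,ds .
\end{equation}
By inclusion-exclusion, with $V$ running over the nonempty sets of neighbors of the origin,
\[
W(u)=\sum_V(-1)^{|V|+1}\Big(e^{-u\cp(V)}-e^{-u\cp(V\cup\{0\})}\Big).
\]
Let $v_d$ be the volume of the unit ball of $\RR^d$, and $\lambda_d$ the principal Dirichlet eigenvalue of $-\Delta$ in this ball. Let $\psi\ge0$ be the corresponding eigenfunction, extended by zero, with $\int\psi^2=1$. We define a radius $\rho$ and an energy $a$ by
\begin{equation}\label{def-rho}
\rho=\Big(\frac{\lambda_d}{d^2(d-1)v_d\,\sigma}\cdot\frac{n}{\sqrt\beta}\Big)^{\frac1{d+1}},
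\qquad
a=\frac{\lambda_d\,n}{2d\,\rho^2}+\sigma\sqrt\beta\;dv_d\,\rho^{d-1}.
\end{equation}
This value of $\rho$ minimizes the expression defining $a$, whose two terms are then equal to $\frac{d-1}{d+1}a$ and $\frac2{d+1}a$. Explicitly,
\[
a=\Theta_d\,\beta^{\frac1{d+1}}\,n^{\frac{d-1}{d+1}},\qquad\text{with}\quad
\Theta_d=\frac{d+1}2\,(dv_d\,\sigma)^{\frac2{d+1}}\Big(\frac{\lambda_d}{d(d-1)}\Big)^{\frac{d-1}{d+1}}.
\]
Write $B(x,r)$ for the set of sites within Euclidean distance $r$ of $x$. For $\eps>0$, let $\kA_\eps$ be the event that for some $x\in\Z^d$,
\begin{equation}\label{def-A}
\big|\R_n\,\triangle\,B(x,\rho)\big|\le\eps\rho^d
\qquad\text{and}\qquad
\sup_\chi\Big|\frac1n\sum_{i=0}^n\chi\Big(\frac{S_i-x}\rho\Big)-\int\chi\,\psi^2\Big|\le\eps,
\end{equation}
where the supremum is over the $1$-Lipschitz functions $\chi:\RR^d\to[-1,1]$. Here is our main result.

\begin{theorem}\label{theo-main}
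Assume $d\ge3$. In the limit \eqref{regime},
\[
-\log Z_n(\beta)\ \sim\ \Theta_d\,\beta^{\frac1{d+1}}\,n^{\frac{d-1}{d+1}}.
\]
Moreover, for any $\eps>0$ there is $c>0$ such that eventually $\Q_n^\beta(\kA_\eps)\ge1-e^{-ca}$.
\end{theorem}

\begin{remark}
One may let $n\to\infty$ first. Thus for any $\eps>0$ and any \emph{fixed} $\beta\le\beta_0(\eps)$, we have $\Q_n^\beta(\kA_\eps)\to1$ as $n\to\infty$. This is the rotational invariance predicted in \cite{BY}. We do not prove that an exact limit shape exists at fixed $\beta$, nor convergence in Hausdorff distance, and we do not treat the planar case.
\end{remark}

The surface tension in \eqref{def-rho} is $\sigma\sqrt\beta$, although a flat boundary would only cost order $\beta$ per unit area. The reason is that the walk prefers a porous interface, of width $\beta^{-1/2}$. Our second result describes it. A function of a set $\Lambda\subset\Z^d$ is \emph{local} if it depends only on $\Lambda\cap B(0,r)$, for some $r$.

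\begin{theorem}\label{theo-local}
For any local function $\chi$, in the limit \eqref{regime} and in $\Q_n^\beta$-probability,
\[
\frac{\sqrt\beta}{dv_d\,\rho^{d-1}}\sum_{x\in\partial\R_n}\chi(\R_n-x)\ \longrightarrow\
\frac1{\sqrt{2d}}\int_0^\infty\frac{\E\big[\chi(\kI^{s^2})\,;\,0\in\partial\kI^{s^2}\big]}{\sqrt{W(s^2)}}\,ds .
\]
In particular, $\beta|\partial\R_n|/a\to1/(d+1)$.
\end{theorem}

In other words, seen from a typical boundary site, the polymer is a mixture of conditioned interlacements of all intensities. Going back to the unweighted walk, we obtain the exact cost of a sublinear boundary.

\begin{corollary}\label{cor-tail}
If $n\to\infty$ and $n^{\frac{d-1}{d+1}}\ll y_n\ll n$, then
\[
-\log\pp\big(|\partial\R_n|\le y_n\big)\ \sim\ d\,\Big(\frac{\Theta_d}{d+1}\Big)^{\frac{d+1}d}\Big(\frac{n^{d-1}}{y_n}\Big)^{\frac1d}.
\]
\end{corollary}

These results follow from two bounds, which we state for slightly more general energies. Call \emph{weight} a local function $\varphi\ge0$ such that $\varphi(\Lambda)>0$ if and only if $0\in\partial\Lambda$. Given a weight, set
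\[
\kH_n=\sum_{x\in\Z^d}\varphi(\R_n-x),\qquad W(u)=\E[\varphi(\kI^u)],
\]
and define $\sigma$, $\rho$, $a$ and $\kA_\eps$ from this function $W$. Both $|\partial\R_n|$ and the size of the edge boundary are of the form $\kH_n$.

\begin{proposition}\label{prop-lower}
For any weight, $\E[e^{-\beta\kH_n}]\ge e^{-(1+o(1))a}$.
\end{proposition}

\begin{proposition}\label{prop-upper}
For any weight and any $\eps>0$, there is $c>0$ such that eventually
\[
\E\big[e^{-\beta\kH_n}\big]\le e^{-(1-\eps)a}\qquad\text{and}\qquad
\E\big[e^{-\beta\kH_n}\,;\,\kA_\eps^c\big]\le e^{-(1+c)a}.
\]
\end{proposition}

Let us explain the idea. A walk with slowly varying local times $f^2$ looks near $x$ like $\kI^{f(x)^2}$. This is the Swiss cheese picture of van den Berg, Bolthausen and den Hollander \cite{BBH}, in the form given to it by Sznitman \cite{Sz2}. It suggests minimizing
\begin{equation}\label{functional}
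\int\Big(\frac1{2d}|\nabla f|^2+\beta\,W(f^2)\Big),\qquad\text{subject to}\quad\int f^2=n .
\end{equation}
The potential $W$ vanishes at zero and at infinity. So \eqref{functional} is a two-well functional of Modica--Mortola type \cite{Mo}, and $\sigma\sqrt\beta$ is the cost of going from one well to the other. An isotropic surface tension arises in the same way for Ising models with Kac potentials \cite{ABCP}.

The difficulty is that the ratio $\rho\sqrt\beta$, between the radius and the width of the interface, may grow arbitrarily fast compared with $1/\beta$. A large deviation principle for \eqref{functional} would leave errors proportional to the volume, whereas $a$ is of surface order. We therefore record the local times on the fine scale only along long Peierls contours, and we erase the short contours. We also cannot fold the walk on a torus, since this would lose the shape of the range. Compactness comes instead from a martingale estimate, showing that the time spent in dilute regions produces a proportional amount of boundary.

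\vspace{0.2cm}
Section~\ref{sec-notation} gathers notation and classical estimates. Proposition~\ref{prop-lower} is proved in Section~\ref{sec-lower}. Section~\ref{sec-range} contains two estimates on the unweighted walk, which are used in Section~\ref{sec-upper} to prove Proposition~\ref{prop-upper}. The two theorems and the corollary are deduced in Section~\ref{sec-conseq}. The Appendix deals with the limiting variational problem.

\section{Notation and Prerequisites}\label{sec-notation}
We fix a weight $\varphi$, depending only on the sites of $B(0,r)$. Since $\varphi(\Z^d)=0$, we can write
\begin{equation}\label{expand}
\varphi(\Lambda)=\sum_Ac_A\,\ind\{A\cap\Lambda=\emptyset\},\qquad\text{and}\qquad W(u)=\sum_Ac_A\,e^{-u\cp(A)},
\end{equation}
where $A$ runs over the nonempty subsets of $B(0,r)$. Thus $W$ is smooth, and $W(u)\le C\min(u,e^{-cu})$. It is positive for $u>0$, because two neighboring sites have a larger capacity than one site. We use the scales
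\[
\ell=\beta^{-1/2}\qquad\text{and}\qquad T=\rho/\ell .
\]
Condition \eqref{regime} means that $\ell\to\infty$ and $T\to\infty$, and we have
\begin{equation}\label{scales}
n\asymp T\rho^d,\qquad a\asymp T^{d-1}\ell^{d-2},\qquad a/\beta\asymp\rho^d/T,\qquad\log n\asymp\log T+\log\ell .
\end{equation}

We write $\pp_x$ for the law of the walk started at $x$, $(\kF_i)$ for its filtration, $P$ for its transition operator, and $H_A=\inf\{i\ge1:S_i\in A\}$. The local times are $L_n(x)=\sum_{i=0}^n\ind\{S_i=x\}$, and $L_n(A)=\sum_{x\in A}L_n(x)$. The Dirichlet form is the sum over edges
\[
\kE(f)=\langle f,f-Pf\rangle=\frac1{2d}\sum_{\{x,y\}:\,x\sim y}(f(x)-f(y))^2 .
\]
For finite $A$, with an infimum over finitely supported functions,
\begin{equation}\label{cap}
\cp(A)=\sum_{x\in A}\pp_x(H_A=\infty)=\inf\{\kE(f):\ f=1\text{ on }A\}.
\end{equation}
Green's function $G$ satisfies, for some $g_d>0$, all $x\ne y$ and $y\notin A$ (see \cite{LL}),
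\begin{equation}\label{green}
G(y,x)=\frac{g_d+O(\|x-y\|^{-1})}{\|x-y\|^{d-2}},\qquad
\pp_y(H_A<\infty)=\sum_{x\in A}G(y,x)\,\pp_x(H_A=\infty).
\end{equation}

For $z\in\Z^d$, the \emph{cell} $C_z$ is $z+[0,1]^d$. The \emph{interpolation} of $f:\Z^d\to\RR$ is its extension $F$ to $\RR^d$ which is affine in each variable on each cell. On a cell, $\partial_iF$ is an average of the increments of $f$ in direction $i$. Jensen's inequality, and the equivalence of norms in finite dimension, give
\begin{equation}\label{interp}
\frac1{2d}\int|\nabla F|^2\le\kE(f),\qquad\text{and}\qquad(\osc_{C_z}F)^2\le C\int_{C_z}|\nabla F|^2 .
\end{equation}
For subsets of $\RR^d$, $|\cdot|$ is the Lebesgue measure and $\per$ is the Euclidean perimeter.

An \emph{animal} is a finite subset $\gamma$ of $\Z^d$ which is connected for the relation $\|z-z'\|_\infty\le1$. At most $C^j$ animals of size $j$ contain a given site. The \emph{hull} of $\gamma$ is the smallest rectangular box of $\Z^d$ containing it, and has at most $|\gamma|^d$ sites.

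Finally, we need the classical Donsker--Varadhan bound for convex sets, in a non-asymptotic form.

\begin{lemma}\label{lem-DV}
Let $\kC$ be a nonempty compact convex set of nonnegative functions supported in $\Lambda_n=[-n,n]^d\cap\Z^d$. Then
\[
\pp(L_n\in\kC)\le e\,|\Lambda_n|\,\exp\Big(-\min_{\mu\in\kC}\kE(\sqrt\mu)\Big).
\]
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the convex set of functions $V:\Lambda_n\to\RR$ such that $\langle V,g^2\rangle\le\kE(g)$ for all $g$ supported in $\Lambda_n$. If $h$ is positive on $\Lambda_n$ and zero outside, then $1-Ph/h\in\mathcal V$, because $2g(x)g(y)\le g(x)^2h(y)/h(x)+g(y)^2h(x)/h(y)$. Letting $h$ decrease to $\sqrt\mu$ shows that $\kE(\sqrt\mu)=\sup_{V\in\mathcal V}\langle V,\mu\rangle$.

If $V\in\mathcal V$, then $V\le1$ and $\langle g,Pg\rangle\le\langle e^{-V},g^2\rangle$. Hence the symmetric matrix $e^{V/2}Pe^{V/2}$ on $\Lambda_n$, whose entries are nonnegative, has norm at most one. Therefore $\E[e^{\langle V,L_n\rangle};S_n=y]\le e$ for each $y$, and
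$\pp(L_n\in\kC)\le e|\Lambda_n|\exp(-\min_{\kC}\langle V,\mu\rangle)$.
We optimize over $V$ and use the minimax theorem.
\end{proof}

\section{Lower Bound on the Partition Function}\label{sec-lower}
We prove here Proposition~\ref{prop-lower}, by tilting the walk towards a near minimizer of \eqref{functional}. Tilted walks were used in a similar way by Li \cite{Li} for disconnection problems.

\subsection{The tilted walk}
Fix $\alpha\in(0,1/2)$, and define an increasing Lipschitz function $\zeta$ as follows. On $[0,1]$, let $\zeta(t)=\alpha t$. Then let $\zeta'=\sqrt{2dW(\zeta^2)}$, until the time $t_1$ at which $\zeta=1/\alpha$. For $t\ge t_1$, let $\zeta(t)=(\alpha^{-3}+t-t_1)^{1/3}$. On $[1,t_1]$ the integrand below equals $\sqrt{2/d}\,\sqrt{W(\zeta^2)}\,\zeta'$, so that, with $C$ independent of $\alpha$,
\begin{equation}\label{zeta}
\int_0^\infty\Big(\frac{\zeta'^2}{2d}+W(\zeta^2)\Big)dt\le\sigma+C\alpha .
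\end{equation}
In the rest of the section constants may depend on $\alpha$. Let $D=B(0,\rho-1)$ and $t_x=(\rho-\|x\|)/\ell$. Set $f=0$ outside $D$, and
\[
f(x)=f_1(x)+f_2(x):=\sqrt{n/\rho^d}\ \psi(x/\rho)+\zeta(t_x),\qquad x\in D.
\]
This is a non-increasing function of $\|x\|$. Since $\psi(y)\asymp1-\|y\|$ in the unit ball, we have on $D$
\begin{equation}\label{size-f}
f_1(x)\asymp t_x/\sqrt T,\qquad f_2(x)\asymp\min(t_x,t_x^{1/3}),\qquad 1/\ell\le t_x\le T .
\end{equation}
In particular $f$ takes comparable values at neighboring sites of $D$. The number of sites with $t_x$ in a fixed interval $I$ is equivalent to $dv_d\rho^{d-1}\ell|I|$, and it is at most $C\rho^{d-1}\ell$ for any interval of length one. Riemann sums and dominated convergence then give
\begin{equation}\label{energy-f}
\sum_xf(x)^2\sim n,\qquad
\kE(f)=\frac{\lambda_dn}{2d\rho^2}+\sqrt\beta\,dv_d\rho^{d-1}\int_0^\infty\frac{\zeta'^2}{2d}\,dt+o(a).
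\end{equation}
Indeed, $\sum f_2^2=O(T^{2/3}\rho^d)=o(n)$. The edges leaving $D$ contribute $O(\rho^{d-1}/\ell^2)=o(a)$ to $\kE(f)$. The cross term between $f_1$ and $f_2$ is at most $C(\sqrt T/\rho)\cdot T^{1/3}\rho^{d-1}=o(a)$.

Let $\pp^f$ be the law of the stationary Markov chain on $D$ with conductances $f(x)f(y)$. It jumps from $x$ to $y\sim x$ with probability $f(y)/(2d\,Pf(x))$. With $N=\langle f,Pf\rangle\sim n$, its invariant law and Dirichlet form are
\[
\pi(x)=\frac{f(x)Pf(x)}N\asymp\frac{f(x)^2}n,\qquad
\kE^f(h)=\frac1{2dN}\sum_{\{x,y\}:\,x\sim y}f(x)f(y)(h(x)-h(y))^2 .
\]
Note that $\pi\le C\rho^{-d}$. Up to time $n$, the entropy of $\pp^f$ relative to the simple random walk started from $\pi$ is
\[
n\sum_x\pi(x)\log\frac{f(x)}{Pf(x)}\le n\log\Big(1+\frac{\kE(f)}N\Big)\le(1+o(1))\,\kE(f).
\]
Since $\kH_n$ is invariant under translations, Jensen's inequality yields
\begin{equation}\label{jensen}
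-\log\E[e^{-\beta\kH_n}]\le(1+o(1))\,\kE(f)+\beta\,\E^f[\kH_n].
\end{equation}

We shall use the Poincar\'e inequality
\begin{equation}\label{gap}
\var_\pi(h)\le C\rho^2\,\kE^f(h).
\end{equation}
To prove it, consider a level set $B=\{f^2>t\}$, which is a ball. Join $x\in B$ to $y\in B$ by changing one coordinate after the other, starting with those for which $|y_i|\le|x_i|$. These paths stay in $B$, have length $O(\rho)$, and use each edge $O(\rho^{d+1})$ times. Hence
\[
\sum_{x,y\in B}(h(x)-h(y))^2\le C\rho^{d+2}\sum_{x,y\in B,\ x\sim y}(h(x)-h(y))^2 .
\]
We integrate over $t$, and use that $\pi(x)\pi(y)\le C\rho^{-d}n^{-1}\min(f(x)^2,f(y)^2)$. This gives \eqref{gap}.

\subsection{Avoiding a finite set}
\begin{lemma}\label{lem-avoid}
Fix $t_0>0$ and a finite nonempty set $A$. Uniformly over $x$ with $t_x\ge t_0$,
\[
\pp^f\big(\R_n\cap(x+A)=\emptyset\big)=e^{-f(x)^2\cp(A)}+o(1),
\]
and eventually this probability is at most $e^{-f(x)^2\cp(A)/2}$.
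\end{lemma}
\begin{proof}
We use the exponential approximation of hitting times, as in Aldous and Brown \cite{AB}. Let $\lambda$ be the minimum of $\kE^f(h)$ over the functions $h$ vanishing on $x+A$ with $\pi(h^2)=1$, and let $h\ge0$ be a minimizer. The chain killed on $x+A$ is a self-adjoint operator of norm $1-\lambda$, with eigenfunction $h$. So the probability to be estimated is at most $(1-\lambda)^n$. Decomposing the function $1$ along $h$ and its orthogonal complement, we see that it differs from $(1-\lambda)^n$ by at most
\[
2\big(1-\pi(h)^2\big)=2\var_\pi(h)\le C\rho^2\lambda .
\]
As $f(x)^2/n\le C\rho^{-d}$ and $d\ge3$, it suffices to show that $n\lambda/f(x)^2\to\cp(A)$, along any sequence of parameters and of sites $x$ with $t_x\ge t_0$.

For fixed $y$ we have $f(x+y)/f(x)\to1$. Testing with $1-\chi(\cdot-x)$, where $\chi$ is finitely supported and equal to one on $A$, gives $\limsup n\lambda/f(x)^2\le\cp(A)$. In particular $\var_\pi(h)\to0$, and so $\pi((h-1)^2)\to0$.

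For the converse, let $R=(\rho+\|x\|)/2$. By \eqref{size-f}, we have $f\ge cf(x)$ on $B(0,R)$. Thus the sum of the squared increments of $h$ in $B(0,R)$ is at most $Cn\lambda/f(x)^2\le C$. Let $p=2d/(d-2)$. The Sobolev--Poincar\'e inequality in a Euclidean ball, whose constant does not depend on the radius, applies to the interpolation of $h$. It provides a number $\bar h$ such that
\[
\sum_{y\in B(0,R-2\sqrt d)}|h(y)-\bar h|^p\le C .
\]
Since $\pi\asymp\rho^{-d}$ on $B(0,\rho/4)$, we must have $\bar h\to1$. Also $R-\|x\|\to\infty$. Hence, along subsequences, $1-h(x+\cdot)$ converges pointwise to a function $\chi$ on $\Z^d$ which is $p$-summable and equal to one on $A$. Applying \eqref{cap} to $(\chi-s)_+/(1-s)$ and letting $s\to0$ gives $\kE(\chi)\ge\cp(A)$. By Fatou's lemma, $\liminf n\lambda/f(x)^2\ge\cp(A)$.
\end{proof}

By \eqref{expand}, \eqref{size-f} and Lemma~\ref{lem-avoid}, $\E^f[\varphi(\R_n-x)]$ converges to $W(\zeta(t)^2)$ when $t_x\to t\in(0,\infty)$. It is bounded by $Ce^{-c\zeta(t_x)^2}$ on $D$, and it vanishes outside $D$. By dominated convergence,
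\[
\beta\,\E^f[\kH_n]\sim\sqrt\beta\,dv_d\rho^{d-1}\int_0^\infty W(\zeta^2)\,dt .
\]
We combine this with \eqref{zeta}, \eqref{energy-f} and \eqref{jensen}, and let $\alpha\to0$. This proves Proposition~\ref{prop-lower}.

\section{Two Estimates on the Range}\label{sec-range}
This section concerns the unweighted walk, and $\beta$ plays no role in it.

\subsection{Regular blocks}
Given an integer $m$, we call \emph{blocks} the sets $B_z=mz+\{0,\dots,m-1\}^d$, for $z\in\Z^d$. Define
\[
u_z=m^{-d}L_n(B_z),\qquad p_z(A)=m^{-d}\,\big|\{x\in B_z:\ (x+A)\cap\R_n=\emptyset\}\big| .
\]
Given $\eta\in(0,1)$, we say that $z$ is \emph{regular} if
\begin{equation}\label{def-regular}
\big|p_z(A)-e^{-u_{z'}\cp(A)}\big|\le\eta\qquad\text{whenever }\ \emptyset\ne A\subset B(0,r)\ \text{ and }\ \|z'-z\|_\infty\le1 .
\end{equation}
The next lemma is close in spirit to the coarse graining estimates of \cite{Sz2}.

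\begin{lemma}\label{lem-regular}
For any $\eta$ there is $c_\eta>0$ such that, for all $m$ large enough, all $n$ and all finite $I\subset\Z^d$,
\[
\pp(\text{no }z\in I\text{ is regular})\le\exp\big(-c_\eta\,m^{d-2}|I|\big).
\]
\end{lemma}
\begin{proof}
Fix $b>1$ with $e^{-(b-1)\cp(\{0\})}\le\eta/2$. Let $K$ be large, to be chosen in terms of $\eta$, and set
\[
\omega=g_d(Km)^{2-d},\qquad J=\lceil b/\omega\rceil .
\]
Given $z$, let $s_1<t_1<s_2<\dots$ be the successive times, possibly infinite, at which the walk is in $B(mz,Km)$ and then outside $B(mz,K^2m)$. We call $[s_j,t_j]$ the $j$-th excursion. Fix $A$ and $z'$ as in \eqref{def-regular}. Let $X_j$ and $Y_j$ be the values of $u_{z'}$ and $p_z(A)$ computed at time $t_j$, with $X_0=0$ and $Y_0=1$. These quantities only involve sites $x$ with $\|x-mz\|\le3\sqrt d\,m$, so they only change during excursions.

For such $x$, \eqref{green} gives $G(y,x)=\omega(1+O(1/K))$ if $\|y-mz\|=Km+O(1)$, and $G(y,x)=O(\omega/K)$ if $\|y-mz\|>K^2m$. Using also the second formula in \eqref{green}, we get for $j\ge2$, on $\{s_j<\infty\}$,
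\begin{equation}\label{drift}
\begin{split}
\E[X_j-X_{j-1}\mid\kF_{s_j}]&=\omega+O(\omega/K),\\
\E[Y_j-Y_{j-1}\mid\kF_{s_j}]&=-\omega\cp(A)\,Y_{j-1}+O(\omega/K).
\end{split}
\end{equation}
For all $j\ge1$, both increments are bounded by $Cm^{-d}(t_j-s_j)$. Given $\kF_{s_j}$, the variable $(t_j-s_j)/m^2$ has an exponential tail, with constants depending only on $K$. In particular the conditional means for $j=1$ are at most $C_Km^{2-d}$ in absolute value.

Subtracting the conditional means from the increments, we obtain two martingales for each pair $(A,z')$, which stay constant after the last excursion. Suppose that they all remain in $[-1/K,1/K]$ up to index $J$. Then \eqref{drift} and the discrete Gronwall lemma show that, for $m$ large and all $j\le J$ with $s_j<\infty$,
\[
|X_j-j\omega|+|Y_j-e^{-j\omega\cp(A)}|\le C_b/K .
\]
For $K$ large this implies that $z$ is regular. Indeed, $u_{z'}$ and $p_z(A)$ are monotone in time. If fewer than $J$ excursions are completed at time $n$, they lie between two consecutive values of $X$ and $Y$. Otherwise, both terms in \eqref{def-regular} belong to $[0,\eta]$, by the choice of $b$. We fix such a $K$.

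Now choose $I'\subset I$, with $|I'|\ge c_K|I|$, such that the balls $B(mz,K^2m+1)$, $z\in I'$, are disjoint. For each $z\in I'$, pick one of its martingales and a sign, and stop the signed martingale at index $J$ or when it exceeds $1/K$. There are at most $C^{|I'|}$ choices. For small $\theta>0$, each increment $\xi$ satisfies $\E[e^{\theta m^{d-2}\xi}\mid\kF_{s_j}]\le e^{C_K\theta^2}$. The excursions attached to different $z\in I'$ occupy disjoint time intervals. We may therefore apply this bound to all of them, in chronological order. Consequently, the probability that all the chosen martingales exceed $1/K$ is at most
\[
\exp\Big(-|I'|\big(\theta m^{d-2}/K-C_K\theta^2J\big)\Big).
\]
Since $J\le C_Km^{d-2}$, the lemma follows by taking $\theta$ small.
\end{proof}

\subsection{Time spent in dilute regions}
Given an integer $M$, we call \emph{boxes} the sets $Q=Mz+\{0,\dots,M-1\}^d$. Let $Q^*$ be the concentric cube of side $7M$. We say that $Q$ is \emph{dense} if $|\R_n\cap Q^*|\ge\eta_0M^d$, and we denote by $\kU$ the union of the dense boxes. For $E\subset\Z^d$, let $E^+$ be the set of sites within distance $2M$ of $E$.

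\begin{lemma}\label{lem-dilute}
One can choose $\eta_0>0$ and $C$, depending only on $d$, such that the following holds. For $M\ge C$, $n\ge2$, $t\ge\log n$ and $E\subset\Z^d$, with probability at least $1-2e^{-t}$,
\begin{equation}\label{dilute}
L_n(E\setminus\kU)\le C\big(|\partial\R_n|+|E\cap\kU|+|E^+\setminus E|+M^2t\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\tau_0=0$ and $x_i=S_{\tau_i}$, where $\tau_{i+1}$ is the first exit time from $B(x_i,M)$ after $\tau_i$. This cuts the path into pieces, of durations $\Delta_i=\tau_{i+1}-\tau_i$. Given $\kF_{\tau_i}$, the variable $\Delta_i/M^2$ has a uniform exponential tail. Say that the piece $i$ is \emph{dilute} if
\[
\operatorname{dist}(x_i,E)\le M+1\qquad\text{and}\qquad|\R_{\tau_i}\cap B(x_i,M+2)|<\eta_0M^d .
\]
At the end of a dilute piece, we \emph{mark} the sites of $B(x_i,M/2)\setminus\R_{\tau_{i+1}}$ which are adjacent to $\R_{\tau_{i+1}}$ but not to $\R_{\tau_i}$. No site is marked twice. Let $N_i^+$ be the number of these new marks. Let $N_i^-$ be the number of previously marked sites that the piece visits for the first time.

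Consider a dilute piece. If $\eta_0$ is small, at least $cM^d$ sites $y\in B(x_i,M/2)$ are at graph distance two or more from $\R_{\tau_i}$. By \eqref{green}, the piece reaches a neighbor of such a site $y$ with probability at least $cM^{2-d}$. The walk then avoids $y$ forever with probability $\pp(H_{\{0\}}=\infty)>0$. Thus $\E[N_i^+\mid\kF_{\tau_i}]\ge cM^2$. On the other hand, all earlier marks are adjacent to $\R_{\tau_i}$, so at most $2d\eta_0M^d$ of them lie in $B(x_i,M+1)$. As $\sum_{y\in A}G(x,y)\le C|A|^{2/d}$ for any finite $A$, we get $\E[N_i^-\mid\kF_{\tau_i}]\le C\eta_0^{2/d}M^2$.

We can therefore fix $\eta_0$ and $c_0>0$ such that, for dilute pieces, the variables
\[
\xi_i=M^{-2}\big(N_i^+-N_i^--c_0\Delta_i\big)
\]
have conditional mean bounded below by a positive constant. Since $|\xi_i|\le C\Delta_i/M^2$, there is $\theta>0$ with $\E[e^{-\theta\xi_i}\mid\kF_{\tau_i}]\le1$. Define $j$ by $\tau_j\le n<\tau_{j+1}$. By the maximal inequality for supermartingales, and a union bound over $j\le n$, with probability at least $1-2e^{-t}$,
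\begin{equation}\label{marks}
c_0\sum_{i<j\text{ dilute}}\Delta_i\le\sum_{i<j\text{ dilute}}(N_i^+-N_i^-)+\frac{M^2t}\theta,
\qquad\text{and}\qquad\Delta_j\le CM^2t .
\end{equation}

Observe that a piece $i\le j$ which is not dilute either avoids $E$ or is contained in $\kU$. Hence $L_n(E\setminus\kU)\le\sum_{i<j\text{ dilute}}\Delta_i+\Delta_j$. The sum on the right of \eqref{marks} counts the sites marked by time $\tau_j$ whose first visit does not occur in a dilute piece $i<j$. At most $2d|\partial\R_n|$ of them are unvisited at time $n$, and at most $\Delta_j$ are visited by the piece $j$. The others lie in $E^+$ and are visited by a piece which is not dilute, so they belong to $(E\cap\kU)\cup(E^+\setminus E)$. This proves \eqref{dilute}.
\end{proof}

\section{Coarse Graining of the Interface}\label{sec-upper}
We now prove Proposition~\ref{prop-upper}.

\subsection{Parameters and contours}
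We choose four parameters $\delta$, $\alpha$, $\eta$ and $\kappa$, in this order. Given a small $\delta>0$, set
\[
w(s)=\big(\sqrt{W(s^2)}-\delta\big)_+,\qquad\Phi(s)=\int_0^sw,\qquad\Phi_\infty=\int_0^\infty w>0 .
\]
The function $w$ is Lipschitz with compact support in $(0,\infty)$, and $\sigma_\delta:=(1-\delta)\sqrt{2/d}\;\Phi_\infty$ increases to $\sigma$ as $\delta\downarrow0$. Choose $\alpha\in(0,1)$ such that $w$ vanishes outside $(\alpha,1/\alpha)$, and
\begin{equation}\label{alpha}
7^d\alpha^2\le\eta_0/2,\qquad e^{-\cp(\{0\})/\alpha^2}\le\delta/2 .
\end{equation}
We use blocks of side $m$ and boxes of side $M$, where
\[
m=\lfloor\kappa\ell\rfloor,\qquad M=km,\qquad k=\lfloor T^{2/5}\rfloor .
\]
Set
\[
f_z=\sqrt{u_z},\qquad h_z=m^{-d}\sum_{x\in B_z}\varphi(\R_n-x),\qquad\text{so that}\quad\kH_n=m^d\sum_zh_z .
\]
Say that $z$ is \emph{empty} if $f_z\le\alpha$, and \emph{full} if $f_z\ge1/\alpha$. Say that $z$ is \emph{mixed} unless the $2^d$ corners of the cell $C_z$ are all empty or all full. A \emph{contour} is a maximal animal of mixed sites. It is \emph{long} if it has more than $\log T$ elements, and \emph{short} otherwise. Let $\Gamma$ be the union of the long contours. It is contained in $[-n-1,n]^d$.

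We partition $[0,\infty)$ into $[0,\alpha]$, $[1/\alpha,\infty)$, and finitely many intervals of length at most $\eta$. Let $J_z$ be the closure of the interval containing $f_z$. We choose $\eta$, depending only on $\delta$ and $\alpha$, so small that every regular $z$ has the following properties.
\begin{itemize}
\item[(R1)] $w(s)^2\le h_z$ for all $s\in J_z$.
\item[(R2)] If $z$ is mixed, then $h_z\ge\eta$.
\item[(R3)] If $z$ is full, then $|B_z\setminus\R_n|\le\delta m^d$.
\end{itemize}
This is possible. By \eqref{expand}, regularity gives $|h_z-W(u_{z'})|\le C\eta$ for every corner $z'$ of $C_z$. Then (R1) holds because $w(s)^2\le W(s^2)-\delta^2$ whenever $w(s)>0$. By \eqref{def-regular}, $C_z$ cannot have both an empty and a full corner. So if $z$ is mixed, some corner satisfies $\alpha<f_{z'}<1/\alpha$, and (R2) follows from the positivity of $W$. Finally (R3) follows from \eqref{def-regular} and \eqref{alpha}.

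The parameter $\kappa\in(0,1)$ is fixed in Step 4 below. In this section the symbols $O(\cdot)$ and $o(\cdot)$ may depend on the four parameters, but are uniform in the path. We write $C_\delta$ for constants which depend on $\delta,\alpha,\eta$ but \emph{not on} $\kappa$. With $c_\eta$ from Lemma~\ref{lem-regular}, set $q=c_\eta m^{d-2}$. By \eqref{scales}, and since $d\ge3$,
\begin{equation}\label{scales2}
\frac aq=O(T^{d-1}),\qquad\log\ell=o(q),\qquad\frac{T^d}{k^d}\log n=o(a),\qquad M^2a=o(\rho^d).
\end{equation}

\subsection{Proof of Proposition~\ref{prop-upper}}
There are five steps. We first discard an event of negligible weight. We then erase the short contours, and bound the perimeter of what remains. The third step attaches to each path a function whose Dirichlet form measures its cost. The fourth step splits this cost into a bulk term and a surface term, and the last one identifies the ball.

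\step1 We construct an event $\kG$, with
\begin{equation}\label{good}
\E\big[e^{-\beta\kH_n}\,;\,\kG^c\big]\le4e^{-2a}\qquad\text{eventually},
\end{equation}
on which the following four properties hold.
\begin{itemize}
\item[(G1)] $\beta\kH_n\le2a$. Hence $|\partial\R_n|=o(\rho^d)$ and, by (R2), there are $O(T^{d-1})$ regular mixed sites.
\item[(G2)] $|\Gamma|=O(T^{d-1})$, and $\Gamma$ contains at most $3a/q$ irregular sites.
\item[(G3)] Call $z$ \emph{spoiled} if it is irregular, or mixed, or in the hull of a short contour. If there are $j$ dense boxes, the number of spoiled $z$ with $B_z\subset\bigcup_{Q\text{ dense}}Q^*$ is $o(jk^d+T^d)$.
\item[(G4)] \eqref{dilute} holds with $t=3a$, for $E=\Z^d$ and for all $E=\Z^d\setminus B(x,\rho)$ with $x\in\Lambda_{2n}$.
\end{itemize}
The failure of (G1) contributes at most $e^{-2a}$ to \eqref{good}. So does the failure of (G4), by Lemma~\ref{lem-dilute}.

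For (G2), consider the subsets $I$ of $[-n-1,n]^d$ which are disjoint unions of animals with more than $\log T$ elements. The number of those of size $N$ is at most
\begin{equation}\label{count}
C^N(2n+2)^{dN/\log T}\le e^{CN\log\ell}.
\end{equation}
By Lemma~\ref{lem-regular}, such a set contains $i$ or more irregular sites with probability at most $2^Ne^{-qi}$. Thus, with probability at least $1-e^{-2a}$, each of these sets $I$ contains at most $(2a+C|I|\log\ell)/q$ irregular sites. Take $I=\Gamma$. Then (G1) and \eqref{scales2} give $|\Gamma|\le O(T^{d-1})+o(|\Gamma|)$, and (G2) follows.

For (G3), fix $j\geq1$ boxes meeting $\Lambda_{2n}$, and let $I$ be the set of $z$ such that $B_z$ lies in one of their enlargements $Q^*$. Let $\mathcal S$ be the set of animals with at most $\log T$ elements whose hull meets $I$. It has at most $|I|C^i$ members of size $i$. For $\gamma\in\mathcal S$ let
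\[
\theta_\gamma=\frac{q\,|\gamma|^d}{2(\log T)^{d-1}}\le\frac{q|\gamma|}2 .
\]
Let $\Sigma$ be the maximum of $\sum\theta_\gamma$ over the families of disjoint animals of $\mathcal S$ made only of irregular sites. Expanding $\prod(1+(e^{\theta_\gamma}-1))$ and using Lemma~\ref{lem-regular}, we get
\[
\E[e^\Sigma]\le\exp\Big(\sum_{\gamma\in\mathcal S}(e^{\theta_\gamma}-1)e^{-q|\gamma|}\Big)
\le\exp\Big(\sum_{\gamma\in\mathcal S}\theta_\gamma e^{-q|\gamma|/2}\Big)
\le\exp\Big(\frac{C|I|\,q\,e^{-q/2}}{(\log T)^{d-1}}\Big).
\]
There are at most $n^{Cj}$ choices for the boxes, and $|I|\le j(7k)^d$. So with probability at least $1-e^{-2a}$, for all $j$, all choices of boxes and all such families,
\[
\sum_\gamma|\gamma|^d\le Ce^{-q/2}jk^d+\frac{2(\log T)^{d-1}}q\,(2a+Cj\log n)=o(jk^d+T^d).
\]
We apply this to the dense boxes. The family consists of the short contours in $\mathcal S$ with no regular site, and of the remaining irregular sites of $I$, taken as singletons. Any spoiled site of $I$ outside the hulls of this family lies in $\Gamma$, or in the hull of a short contour containing a regular site. By (G1) and (G2) there are $O(T^{d-1}\log^dT)$ of those. This proves (G3).

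\step2 Fix a path in $\kG$. Let $\overline\Gamma$ be the union of the cells $C_z$ with $z\in\Gamma$, and $\overline\kU$ the union of the cells $C_z$ with $B_z\subset\kU$. Call $\hat f:\Z^d\to[0,\infty)$ \emph{compatible} if $\hat f_z\in J_z$ for all $z\in\overline\Gamma\cap\Z^d$. For instance $(f_z)$ is compatible. We show that
\begin{equation}\label{volume}
|\kU|=O(\rho^d),\qquad|\kU\setminus\R_n|\le\delta|\kU|+o(\rho^d),
\end{equation}
and that, if $F$ is the interpolation of a compatible function, there is a bounded open set $\Omega\subset\RR^d$ with
\begin{equation}\label{omega}
(1-\delta)\,\Phi_\infty\per(\Omega)\le\int_{\overline\Gamma}w(F)|\nabla F|,\qquad\text{and}\qquad|\overline\kU\setminus\Omega|=o(T^d).
\end{equation}

Only the values of $F$ on $\overline\Gamma$ matter in \eqref{omega}, so we may assume that $\hat f_z=f_z$ outside $\overline\Gamma$. Let $g_0=\Phi(F)$. If $z$ is not mixed, then $g_0$ is constant on $C_z$, equal to $0$ if $z$ is empty and to $\Phi_\infty$ if $z$ is full. For a contour $\gamma$, let $\overline\gamma$ be the union of its cells. These compact sets are pairwise disjoint. Near any point, the vector field $\ind_{\overline\gamma}\nabla g_0$ therefore coincides almost everywhere with $\nabla g_0$ or with $0$. It is thus curl-free, and is the gradient of a Lipschitz function $g_\gamma$ on $\RR^d$. As the complement of a rectangular box is connected, we may take $g_\gamma=0$ outside the cells indexed by the hull of $\gamma$. Define
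\[
g=g_0-\sum_{\gamma\text{ short}}g_\gamma .
\]
This function has compact support, and agrees with $g_0$ on $C_z$ whenever $z$ is not spoiled. Moreover
\begin{equation}\label{TV}
\int|\nabla g|=\int_{\overline\Gamma}w(F)|\nabla F|\le d\,\Phi_\infty|\Gamma|=O(T^{d-1}),
\end{equation}
where we used that $F$ is monotone along each coordinate segment of a cell.

Let $Q$ be one of the $j$ dense boxes. An empty block contains at most $\alpha^2m^d$ sites of the range. By \eqref{alpha}, at least $\eta_0k^d/2$ blocks of $Q^*$ are not empty. Call $Q$ \emph{clean} if at most $\eta_0k^d/4$ blocks of $Q^*$ are spoiled. By (G3), all but $o(j+T^d/k^d)$ dense boxes are clean. If $Q$ is clean, then $g=\Phi_\infty$ on a fixed fraction of the cube formed by the cells of $Q^*$. By the $L^1$ Poincar\'e inequality, the integral of $|g-\Phi_\infty|$ over this cube is at most $Ck$ times that of $|\nabla g|$. Let $\overline\kU_0\subset\overline\kU$ correspond to the clean boxes. Summing over them gives
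\begin{equation}\label{L1}
\int_{\overline\kU_0}|g-\Phi_\infty|\le Ck\int|\nabla g|=o(T^d).
\end{equation}
By \eqref{TV} and Sobolev's inequality, $|\{g>\Phi_\infty/2\}|=O(T^d)$. Hence $|\overline\kU_0|=O(T^d)$. It follows that $j=O(T^d/k^d)$, which is the first part of \eqref{volume}. It also follows that $|\overline\kU\setminus\overline\kU_0|=o(T^d)$, and that only $o(T^d)$ blocks of $\kU$ are spoiled. By \eqref{L1}, all but $o(T^d)$ blocks of $\kU$ are then regular and full, and (R3) gives the second part of \eqref{volume}.

By the coarea formula, there is $s\in(0,(1-\delta)\Phi_\infty)$ such that $\Omega=\{g>s\}$ satisfies the first part of \eqref{omega}. The second part follows from \eqref{L1}. We also note that (G1), (G4), \eqref{scales2} and \eqref{volume} give
\begin{equation}\label{time-out}
L_n(\kU^c)=O(\rho^d)=o(n).
\end{equation}

\step3 The \emph{description} of a path in $\kG$ consists of the set $\Gamma$, the intervals $J_z$ for $z\in\overline\Gamma\cap\Z^d$, the dense boxes $Q$, and their local times $L_n(Q)$. By (G2), \eqref{count}, \eqref{volume} and \eqref{scales2}, the number of descriptions is at most
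\[
\exp\Big(O(T^{d-1}\log\ell)+O(T^dk^{-d}\log n)\Big)=e^{o(a)} .
\]
Given a description, let $\kC$ be the set of functions $\mu\ge0$ supported in $\Lambda_n$, with total mass $n+1$, such that $\mu(Q)=L_n(Q)$ for all dense $Q$, and such that
\[
\hat f_z:=\big(m^{-d}\mu(B_z)\big)^{1/2}
\]
is compatible. This set is compact and convex, and contains $L_n$. For each description, fix a minimizer $\mu$ of $\kE(\sqrt\mu)$ over $\kC$, and let $\kE_*$ be the minimum. In this way $\mu$ and $\kE_*$ become functions of the path. Summing Lemma~\ref{lem-DV} over the descriptions yields
\begin{equation}\label{expmoment}
\E\big[e^{\kE_*}\,;\,\kG\big]\le e^{o(a)} .
\end{equation}
It remains to bound $\kE_*+\beta\kH_n$ from below, path by path.

\step4 Fix a path in $\kG$ such that $\kE_*+\beta\kH_n\le2a$. Let $F$ be the interpolation of the function $\hat f$ built from $\mu$. With $e_i$ a basis vector, the triangle inequality in $\ell^2(B_z)$ and Cauchy--Schwarz give
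\[
m^d(\hat f_{z+e_i}-\hat f_z)^2\le m\sum_{x\in B_z}\sum_{l=0}^{m-1}\Big(\sqrt{\mu(x+(l+1)e_i)}-\sqrt{\mu(x+le_i)}\Big)^2 .
\]
Summing over $z$ and $i$, and using \eqref{interp}, we obtain
\begin{equation}\label{coarse}
\frac{m^{d-2}}{2d}\int|\nabla F|^2\le\kE_*\le2a .
\end{equation}
Since $w$ is Lipschitz and vanishes on $[1/\alpha,\infty)$, \eqref{interp} also shows that
\[
\int_{C_z}w(F)|\nabla F|\le w(\hat f_z)\int_{C_z}|\nabla F|\,\ind\{F<1/\alpha\}+C_\delta\int_{C_z}|\nabla F|^2 .
\]
Multiply by $\sqrt{2\beta/d}\;m^{d-1}$, apply $2xy\le x^2+y^2$ to the first term on the right, and sum over $z\in\Gamma$. Since $m\sqrt\beta\le\kappa$, we deduce from \eqref{omega} and \eqref{coarse} that
\begin{equation}\label{modica}
\sigma_\delta\sqrt\beta\,m^{d-1}\per(\Omega)\le\frac{m^{d-2}}{2d}\int_{\{F<1/\alpha\}}|\nabla F|^2+\beta m^d\sum_{z\in\Gamma}w(\hat f_z)^2+C_\delta\kappa a .
\end{equation}
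By (R1) and (G2),
\[
\beta m^d\sum_{z\in\Gamma}w(\hat f_z)^2\le\beta\kH_n+C\beta m^d\,\frac aq\le\beta\kH_n+C_\delta\kappa^2a .
\]
We now fix $\kappa$ so small that these two error terms add up to at most $\delta a$. Let us rescale, and set
\[
\widetilde\psi(y)=\sqrt{\rho^d/n}\,\big(F(\rho y/m)-1/\alpha\big)_+,\qquad\widetilde\Omega=\frac m\rho\,\Omega,\qquad\widetilde\kU=\frac m\rho\,\overline\kU .
\]
The part of \eqref{coarse} coming from $\{F>1/\alpha\}$ equals $\frac n{2d\rho^2}\int|\nabla\widetilde\psi|^2$. Adding it to \eqref{modica}, and recalling the values of the two terms in \eqref{def-rho}, we arrive at
\begin{equation}\label{key}
\kE_*+\beta\kH_n\ge\Big(\frac{\sigma_\delta}\sigma\,\kJ(\widetilde\psi,\widetilde\Omega)-\delta\Big)a,
\end{equation}
where
\begin{equation}\label{def-J}
\kJ(h,\Omega)=\frac{d-1}{d+1}\cdot\frac{\int|\nabla h|^2}{\lambda_d}+\frac2{d+1}\cdot\frac{\per(\Omega)}{dv_d}.
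\end{equation}

Next we locate the mass of $\widetilde\psi^2$. Let $\widehat\psi$ be the function equal to $\sqrt{\rho^d/n}\,\hat f_z$ on $\frac m\rho C_z$, for each $z$. By the definition of $\kC$ and \eqref{time-out}, $\widehat\psi^2$ has total mass $1+1/n$, and mass $o(1)$ outside $\widetilde\kU$. We claim that
\begin{equation}\label{L2}
\|\widetilde\psi-\widehat\psi\|_2=o(1).
\end{equation}
Indeed, by \eqref{interp} and \eqref{coarse}, replacing $F$ by $\hat f_z$ on each cell produces a squared error $O(m^2a/n)=o(1)$. Removing the truncation then produces a squared error of at most $(\alpha^{-2}|\kU|+\mu(\kU^c))/n=o(1)$.

By \eqref{coarse} and Sobolev's inequality, $\widetilde\psi$ is bounded in $L^{2d/(d-2)}$. Since $|\widetilde\kU\setminus\widetilde\Omega|=o(1)$ by \eqref{omega}, H\"older's inequality and \eqref{L2} give
\begin{equation}\label{mass}
\int\widetilde\psi^2=1+o(1),\qquad\int_{\widetilde\kU^c}\widetilde\psi^2=o(1),\qquad\int_{\widetilde\Omega^c}\widetilde\psi^2=o(1).
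\end{equation}

\step5 Let $\eps'\in(0,\eps/3)$ be small, and let $\theta\in(0,1)$ be associated with $\eps'$ by Lemma~\ref{lem-ball} of the Appendix. By \eqref{mass}, that lemma eventually applies to $(\widetilde\psi,\widetilde\Omega)$. Choose $\delta\le\eps'$ small enough, in terms of $\eps'$ and $\theta$. Then \eqref{key} has two consequences. First, every path in $\kG$ satisfies
\begin{equation}\label{first}
\kE_*+\beta\kH_n\ge(1-2\eps')a .
\end{equation}
Second, if $\kE_*+\beta\kH_n\le(1+\theta/2)a$, then $\kJ(\widetilde\psi,\widetilde\Omega)\le1+\theta$. In that case there is $y\in\RR^d$ such that, with $\mathbb B$ the unit ball centered at $y$,
\begin{equation}\label{close}
|\widetilde\Omega\,\triangle\,\mathbb B|+\|\widetilde\psi-\psi(\cdot-y)\|_2\le\eps' .
\end{equation}

Let us check that \eqref{close} eventually implies $\kA_\eps$, if $\eps'$ is small enough. We have $|\widetilde\kU\setminus\mathbb B|\le\eps'+o(1)$. By \eqref{mass}, the integral of $\psi^2(\cdot-y)$ over $\mathbb B\setminus\widetilde\kU$ is at most $\eps'^2+o(1)$. As $\psi$ is positive in the open unit ball, we get $|\widetilde\kU\,\triangle\,\mathbb B|\le\eps''$, where $\eps''$ depends only on $\eps'$ and tends to zero with it. Let $x$ be a site nearest to $\rho y$. Then $x\in\Lambda_{2n}$, and eventually
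\[
|\kU\,\triangle\,B(x,\rho)|\le2\eps''\rho^d .
\]
By \eqref{volume}, $|B(x,\rho)\setminus\R_n|\le C(\eps''+\delta)\rho^d$. Now use (G4) with $E=\Z^d\setminus B(x,\rho)$. Since $|E^+\setminus E|=O(M\rho^{d-1})=o(\rho^d)$, (G1) and \eqref{scales2} give
\[
|\R_n\setminus B(x,\rho)|\le|E\cap\kU|+L_n(E\setminus\kU)\le C\eps''\rho^d .
\]
In the last two bounds $C$ depends only on $d$, so the first condition in \eqref{def-A} holds.

For the second one, recall that $L_n$ and $\mu$ give the same mass to each dense box, and mass $o(n)$ to $\kU^c$. Boxes have diameter $o(\rho)$. Hence, uniformly over the test functions $\chi$,
\[
\frac1n\sum_{i=0}^n\chi\Big(\frac{S_i-x}\rho\Big)=\int\chi(\cdot-y)\,\widehat\psi^2+o(1).
\]
By \eqref{L2} and \eqref{close}, the right side is within $3\eps'+o(1)$ of $\int\chi\psi^2$.

We have thus shown that, eventually, $\kE_*+\beta\kH_n\ge(1+\theta/2)a$ on $\kG\setminus\kA_\eps$. Together with \eqref{first}, \eqref{expmoment} and \eqref{good}, this proves Proposition~\ref{prop-upper}, with $c=\theta/4$.

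\section{Shape, Local Structure and Lower Tail}\label{sec-conseq}
Theorem~\ref{theo-main} follows from Propositions~\ref{prop-lower} and~\ref{prop-upper}, applied to the weight $\varphi(\Lambda)=\ind\{0\in\partial\Lambda\}$. From now on $W$, $\sigma$, $\rho$ and $a$ refer to this weight.

\subsection{Proof of Theorem~\ref{theo-local}}
Let $X_n=\sum_{x\in\partial\R_n}\chi(\R_n-x)$. For $|t|$ small, $\varphi_t=(1+t\chi)\varphi$ is a weight, with energy $|\partial\R_n|+tX_n$. The corresponding constant is
\[
\sigma(t)=\sqrt{\frac2d}\int_0^\infty\Big(W(s^2)+t\,\E\big[\chi(\kI^{s^2})\,;\,0\in\partial\kI^{s^2}\big]\Big)^{1/2}ds .
\]
The expectation is bounded in absolute value by $\|\chi\|_\infty W(s^2)$. So $\sigma(t)$ is differentiable at zero, and $\sigma'(0)$ is the limit announced in the theorem. Propositions~\ref{prop-lower} and~\ref{prop-upper}, applied to $\varphi_t$ and to $\varphi$, give
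\[
\frac1a\log\int e^{-t\beta X_n}\,d\Q_n^\beta\ \longrightarrow\ 1-\Big(\frac{\sigma(t)}\sigma\Big)^{\frac2{d+1}} .
\]
The exponential Chebyshev inequality, with $t$ small of either sign, shows that $\beta X_n/a$ converges in probability to $\frac2{d+1}\sigma'(0)/\sigma$. We conclude by recalling that $\frac2{d+1}a=\sigma\sqrt\beta\,dv_d\rho^{d-1}$. When $\chi=1$ we have $\sigma'(0)=\sigma/2$, which gives the last assertion.

\subsection{Proof of Corollary~\ref{cor-tail}}
Choose $\beta=\beta_n$ such that $a=(d+1)\beta y_n$, that is
\[
\beta y_n=\Big(\frac{\Theta_d}{d+1}\Big)^{\frac{d+1}d}\Big(\frac{n^{d-1}}{y_n}\Big)^{\frac1d}.
\]
The two assumptions on $y_n$ are then exactly \eqref{regime}. By Theorem~\ref{theo-main},
\[
\pp(|\partial\R_n|\le y_n)\le e^{\beta y_n}Z_n(\beta)=e^{-(d+o(1))\beta y_n}.
\]
Conversely, fix $s>1$. By Theorem~\ref{theo-local}, under $\Q_n^{s\beta}$ the ratio $|\partial\R_n|/y_n$ converges in probability to $s^{-d/(d+1)}<1$. Undoing the change of measure,
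\[
\pp(|\partial\R_n|\le y_n)\ge Z_n(s\beta)\exp\Big(\big(s^{\frac1{d+1}}-o(1)\big)\beta y_n\Big)
=\exp\Big(-\big(d\,s^{\frac1{d+1}}+o(1)\big)\beta y_n\Big).
\]
It remains to let $s$ decrease to one.

\vskip 1cm
\appendix
\begin{center}{\bf Appendix}\end{center}

\section{Stability of the Ball}
We use two known inequalities. The Faber--Krahn inequality states that, for $h\in H^1(\RR^d)$ with $0<|\{h\ne0\}|<\infty$,
\[
\int|\nabla h|^2\ge\lambda_d\Big(\frac{v_d}{|\{h\ne0\}|}\Big)^{2/d}\int h^2 .
\]
The quantitative isoperimetric inequality \cite{FMP} states that if $|\Omega|=v_dR^d\in(0,\infty)$, then for some ball $\mathbb B$ of radius $R$,
\[
\per(\Omega)\ge dv_dR^{d-1}\Big(1+c\,\frac{|\Omega\,\triangle\,\mathbb B|^2}{R^{2d}}\Big).
\]
Recall the functional $\kJ$ from \eqref{def-J}.

\begin{lemma}\label{lem-ball}
For any $\eps>0$ there is $\theta\in(0,1)$ with the following property. Let $h\in H^1(\RR^d)$ be nonnegative, let $\Omega$ have finite measure and finite perimeter, and assume that
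\[
\Big|\int h^2-1\Big|\le\theta\qquad\text{and}\qquad\int_{\Omega^c}h^2\le\theta .
\]
Then $\kJ(h,\Omega)\ge1-\eps$. If in addition $\kJ(h,\Omega)\le1+\theta$, there is a unit ball $\mathbb B$, with center $y$, such that $|\Omega\,\triangle\,\mathbb B|+\|h-\psi(\cdot-y)\|_2\le\eps$.
\end{lemma}
\begin{proof}
Consider a sequence $(h_j,\Omega_j)$ satisfying the two assumptions with $\theta_j\to0$, and such that $\limsup\kJ(h_j,\Omega_j)\le1$. It suffices to show that $\kJ(h_j,\Omega_j)\to1$, and that after translations $\Omega_j$ and $h_j$ converge to the unit ball and to $\psi$.

Write $|\Omega_j|=v_dR_j^d$. By the isoperimetric inequality, $R_j$ is bounded. The function $(h_j-\theta_j^{1/4})_+$ is nonzero on a set of measure at most $|\Omega_j|+\theta_j^{1/2}$. Its squared $L^2$ distance to $h_j$ is at most $\theta_j^{1/2}|\Omega_j|+\theta_j$. Applying the Faber--Krahn inequality to it, we get
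\[
\kJ(h_j,\Omega_j)\ge\frac{d-1}{d+1}\cdot\frac{1-o(1)}{(R_j+o(1))^2}+\frac2{d+1}\,R_j^{d-1}.
\]
The function $R\mapsto\frac{d-1}{d+1}R^{-2}+\frac2{d+1}R^{d-1}$ has minimum one, attained only at $R=1$. Hence
\[
\kJ(h_j,\Omega_j)\to1,\qquad R_j\to1,\qquad\per(\Omega_j)\to dv_d,\qquad\int|\nabla h_j|^2\to\lambda_d .
\]
By the quantitative isoperimetric inequality, after translations $|\Omega_j\,\triangle\,\mathbb B|\to0$, where $\mathbb B$ is the unit ball centered at the origin. The inequalities of Sobolev and H\"older then give $\int_{\mathbb B^c}h_j^2\to0$. By Rellich's theorem, $(h_j)$ is relatively compact in $L^2(\RR^d)$. Any limit point is a nonnegative function of $H_0^1(\mathbb B)$, with $L^2$ norm one and Dirichlet integral at most $\lambda_d$. It is therefore equal to $\psi$.
\end{proof}

\begin{thebibliography}{ABCP}

\bibitem[ABCP]{ABCP} {\bf G. Alberti, G. Bellettini, M. Cassandro, E. Presutti}, {\it Surface tension in Ising systems with Kac potentials}, J. Stat. Phys. 82 (1996), 743--796.

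\bibitem[AB]{AB} {\bf D. Aldous, M. Brown}, {\it Inequalities for rare events in time-reversible Markov chains I}, in Stochastic Inequalities, IMS Lecture Notes Monogr. Ser. 22 (1992), 1--16.

\bibitem[AS1]{AS1} {\bf A. Asselah, B. Schapira}, {\it Boundary of the range of transient random walk}, Probab. Theory Related Fields 168 (2017), 691--719.

\bibitem[AS2]{AS2} {\bf A. Asselah, B. Schapira}, {\it Moderate deviations for the range of a transient random walk: path concentration}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017), 755--786.

\bibitem[BC]{BC} {\bf N. Berestycki, R. Cerf}, {\it The random walk penalised by its range in dimensions $d\ge3$}, arXiv:1811.04700.

\bibitem[BY]{BY} {\bf N. Berestycki, A. Yadin}, {\it Condensation of random walks and the Wulff crystal}, arXiv:1305.0139. Published as {\it Condensation of a self-attracting random walk}, Ann. Inst. Henri Poincar\'e Probab. Stat. 55 (2019), 835--861.

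\bibitem[BBH]{BBH} {\bf M. van den Berg, E. Bolthausen, F. den Hollander}, {\it Moderate deviations for the volume of the Wiener sausage}, Ann. of Math. 153 (2001), 355--406.

\bibitem[BP]{BP} {\bf M. Biskup, E. B. Procaccia}, {\it Eigenvalue versus perimeter in a shape theorem for self-interacting random walks}, Ann. Appl. Probab. 28 (2018), 340--377.

\bibitem[Bo]{Bo} {\bf E. Bolthausen}, {\it Localization of a two-dimensional random walk with an attractive path interaction}, Ann. Probab. 22 (1994), 875--918.

\bibitem[DFSX]{DFSX} {\bf J. Ding, R. Fukushima, R. Sun, C. Xu}, {\it Geometry of the random walk range conditioned on survival among Bernoulli obstacles}, Probab. Theory Related Fields 177 (2020), 91--145.

\bibitem[DV]{DV} {\bf M. D. Donsker, S. R. S. Varadhan}, {\it On the number of distinct sites visited by a random walk}, Comm. Pure Appl. Math. 32 (1979), 721--747.

\bibitem[FMP]{FMP} {\bf N. Fusco, F. Maggi, A. Pratelli}, {\it The sharp quantitative isoperimetric inequality}, Ann. of Math. 168 (2008), 941--980.

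\bibitem[LL]{LL} {\bf G. F. Lawler, V. Limic}, {\it Random walk: a modern introduction}, Cambridge University Press, 2010.

\bibitem[Li]{Li} {\bf X. Li}, {\it A lower bound for disconnection by simple random walk}, Ann. Probab. 45 (2017), 879--931.

\bibitem[Mo]{Mo} {\bf L. Modica}, {\it The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987), 123--142.

\bibitem[Ok]{Ok} {\bf I. Okada}, {\it The inner boundary of random walk range}, J. Math. Soc. Japan 68 (2016), 939--959.

\bibitem[Sz1]{Sz1} {\bf A.-S. Sznitman}, {\it Vacant set of random interlacements and percolation}, Ann. of Math. 171 (2010), 2039--2087.

\bibitem[Sz2]{Sz2} {\bf A.-S. Sznitman}, {\it On bulk deviations for the local behavior of random interlacements}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023), 801--858.

\end{thebibliography}
\end{document}
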